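\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\KK{\mathbb{K}}
\newcommand\EE{\mathbb{E}}
\newcommand\cT{\mathcal{T}}
\newcommand\cJ{\mathcal{J}}
\newcommand\rp{\mathsf{p}}
\newcommand\rs{\mathsf{s}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\jb[1]{\langle #1\rangle}

\begin{document}
\title{Weak convergence rates for nonlinear fluctuating hydrodynamics and applications to non-Gaussian fluctuations of the simple exclusion process}
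\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the nonlinear equation of fluctuating hydrodynamics, with truncated noise and one explicit renormalization factor, describes the symmetric simple exclusion process beyond the central limit theorem.
Out of equilibrium and in every dimension, it reproduces all joint cumulants of the density field to leading order.
On a lattice of side length $n$, the weak error of the fluctuation field is at most of order $n^{-3/2}\log n$, $n^{-2}\log n$, and $n^{-2}$ in dimensions one, two, and three, whereas Gaussian approximations cannot do better than $n^{-1/2}$, $n^{-1}$, and $n^{-3/2}$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Fluctuating hydrodynamics \cite{spohn,glp} models the symmetric simple exclusion process on a torus with $N=n^d$ sites by the equation
\begin{equation}\label{eq:formal}
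\partial_t\rho=\Delta\rho+\sqrt{2/N}\;\nabla\cdot\big(\sqrt{\rho(1-\rho)}\,\dot W\big),
\end{equation}
where $\dot W$ is vector-valued space-time white noise.
We show that this equation is accurate beyond Gaussian order once its noise is truncated at a frequency $L$ and multiplied by an explicit constant.
The leading weak error has two sources:
\begin{enumerate}[noitemsep,label=\alph*)]
\item the lattice spacing, which contributes $n^{-2}$, and
\item the discarded noise modes $|k|>L$, each of which contributes $N^{-1}|k|^{-2}$.
\end{enumerate}
Both contributions are attained.

The central limit theorem \cite{rav} needs only the linearization of \eqref{eq:formal}, and the large deviation principle \cite{kov} needs only a deterministic variational problem.
The reason to work with the nonlinear stochastic equation is the expectation that it also captures the non-Gaussian corrections at finite $N$.
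To our knowledge this has been proved only for independent and mean-field particles.
The exclusion rule is an interaction of order one at the lattice scale.
It enters the noise through products of neighboring occupation variables, which are not functions of the coarse-grained density.

Our result holds in all dimensions, for all smooth initial profiles with values in $(0,1)$, and for observations at several times.
The $m$-th cumulant of the fluctuation field has size $N^{1-m/2}$, and the equation reproduces it up to a further factor $n^{-1}$, with a logarithm if $d=1$.
The resulting weak rates are listed in Table~\ref{tab:rates}.

Harms and M\"uller \cite{hm} bound the weak error of noise truncations for stochastic evolution equations.
Our first step, as in their work, is to express the error, by means of Kolmogorov's equation, through the difference of the two noise covariances.
We use this equation for polynomial test functions and write it in terms of cumulants.
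The second step is to find a subspace of regular elements which the dynamics preserves.
Here it consists of cumulants which decay in the \emph{sum} of their frequencies, and for the particle system its invariance comes from a Lee--Yang property.
The third step is to convert this regularity into a rate.
The new difficulty is that the noise covariance contains a sum over all modes which is not small term by term.
A contraction argument shows that it cancels, by oscillation for the particles and by renormalization for the equation.

The closest earlier works are the following.
Dirr, Fehrman, and Gess \cite{dfg} show that a version of \eqref{eq:formal} with spatially correlated noise has the same Gaussian limit and the same large deviations as the exclusion process, and \cite{gwz} expands such equations to higher order.
Gess and Konarovskyi \cite{gk} prove the central limit theorem for the exclusion process with rate $n^{-\min\{d/2,1\}}$, for a larger class of test functions than ours.
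Accuracy beyond Gaussian order is known for regularized Dean--Kawasaki equations, which describe independent particles \cite{cf,dkp} or mean-field interactions \cite{cfir,djp}.
Higher correlations of the exclusion process are estimated in \cite{fpsv,dls,eh}.
The Lee--Yang property is due to Borcea, Br\"and\'en, and Liggett \cite{bbl,bb}, and deducing cumulant bounds from zero-free regions is a known device, see \cite{lprs}.
Our contraction argument is modeled on the key estimate of Bertini and Giacomin \cite{bg}.

\begin{table}[h]
\centering
\begin{tabular}{cccc}\toprule
&\multicolumn{2}{c}{Gaussian approximation}&nonlinear equation\\\cmidrule(lr){2-3}
dimension&upper bound \cite{gk}&lower bound&upper bound\\\midrule
1&$n^{-1/2}$&$n^{-1/2}$&$n^{-3/2}\log n$\\
2&$n^{-1}$&$n^{-1}$&$n^{-2}\log n$\\
3&$n^{-1}$&$n^{-3/2}$&$n^{-2}$\\\bottomrule
\end{tabular}
\caption{Weak errors for the fluctuation field of the exclusion process. The last column is Theorem~\ref{thm:main} with $L=\sqrt n$. For the lower bounds see Proposition~\ref{prop:skew}.}
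\label{tab:rates}
\end{table}

\subsection{Notation}

We write $\TT=\R^d/\Z^d$, $\TT_n=(n^{-1}\Z/\Z)^d$, $N=n^d$, and $\KK=\Z^d\cap(-n/2,n/2]^d$.
The unit vectors are $e_1,\dots,e_d$, and $\chi(z)=z(1-z)$.
For $k\in\Z^d$ let $\jb k=1+|k|$ and $\jb k_n=1+\operatorname{dist}(k,n\Z^d)$.
For a measure or function $\rho$ on $\TT$, the integral of $\varphi$ is $\rho(\varphi)$, and $\hat\rho(k)=\rho(e^{-2\pi ik\cdot})$.
The joint cumulant $\kappa$ is complex multilinear, with $\kappa(X)=\EE X$, and $\beta_m(z)$ is the $m$-th cumulant of the Bernoulli law with mean $z$.
The norm of $L^1([0,T])$ is $\|\cdot\|_1$.
Constants $C$ may change from line to line and never depend on $n$, $L$, frequencies, or times in $[0,T]$.
Our rates are
\[
\delta=\frac1N\sum_{k\in\KK,\,|k|>L}\frac1{|k|^2},
\qquad
\epsilon=\frac1N\sum_{k\in\KK}\frac1{\jb k}.
\]
For $L\le n^{1-\gamma}$ with fixed $\gamma>0$ and large $n$, their orders are
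\[
\delta\asymp\begin{cases}(nL)^{-1},&d=1,\\ n^{-2}\log n,&d=2,\\ n^{-2},&d\ge3,\end{cases}
\qquad
\epsilon\asymp\begin{cases}n^{-1}\log n,&d=1,\\ n^{-1},&d\ge2.\end{cases}
\]

\subsection{Main result}

The theorem compares the particle system, marked by $\rp$, with the stochastic equation, marked by $\rs$.
Each is centered at its own mean, as in \cite{gk}; the means differ by $O(n^{-2})$ by \eqref{eq:mean} below.
The equation is a finite-dimensional It\^o equation and has weak solutions by Lemma~\ref{lem:existence}.

\begin{theorem}\label{thm:main}
Let $d\in\N$, $T\in(0,\infty)$, $\gamma\in(0,1/2)$, and $u_0\in C^\infty(\TT;(0,1))$,
and let $\psi\in C^\infty(\R^d;[0,1])$ be even with $\psi(k)=1$ for $|k|\le1/2$ and $\psi(k)=0$ for $|k|\ge1$.
For large $n$ and $L\in[n^\gamma,n^{1-\gamma}]$,
let $\eta$ be the Markov process on $\{0,1\}^{\TT_n}$ which exchanges the values at each pair of neighboring sites at rate $n^2$ and starts from independent variables with $\EE\eta_0(x)=u_0(x)$,
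let $\rho^\rp_t=N^{-1}\sum_x\eta_t(x)\delta_x$,
let $R$ be the Fourier multiplier with symbol $\psi(k/L)$, let
\[
M=\sum_{k\in\Z^d}\psi(k/L)^2,\qquad c=\frac1{1-M/N},\qquad \sigma(z)=\sqrt{c\max\{\chi(z),0\}},
\]
and let $\rho^\rs$ be any probabilistically weak solution of
\begin{equation}\label{eq:spde}
\mathrm d\rho^\rs_t=\Delta\rho^\rs_t\dd t+\sqrt{2/N}\;R\,\nabla\cdot\big(\sigma(\rho^\rs_t)\dd W_t\big),
\qquad
\rho^\rs_0\overset{\text{law}}=R\rho^\rp_0,
\end{equation}
where $W$ is a cylindrical Wiener process on $L^2(\TT;\R^d)$.
Let $m\in\N$, $\varphi_1,\dots,\varphi_m\in C^\infty(\TT;\R)$, and $t_1,\dots,t_m\in[0,T]$, and for $\circ\in\{\rp,\rs\}$ let
\[
X^\circ=\Big(\sqrt N\big(\rho^\circ_{t_i}(\varphi_i)-\EE\rho^\circ_{t_i}(\varphi_i)\big)\Big)_{i=1,\dots,m}.
\]
Then the following bounds hold for all sufficiently large $n$, uniformly in $L$ and $t_1,\dots,t_m$.
\begin{enumerate}
\item If $m\ge2$, then $|\kappa(X^\circ_1,\dots,X^\circ_m)|\le CN^{1-m/2}$ and
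\[
\big|\kappa(X^\rp_1,\dots,X^\rp_m)-\kappa(X^\rs_1,\dots,X^\rs_m)\big|\le
\begin{cases}C\delta,&m=2,\\ CN^{1-m/2}\epsilon,&m\ge3.\end{cases}
\]
\item If $\phi\colon\R^m\to\R$ is a polynomial or a Schwartz function, then
\[
\big|\EE\phi(X^\rp)-\EE\phi(X^\rs)\big|\le C\big(\delta+N^{-1/2}\epsilon\big).
\]
The right-hand side is at most $C\delta$ if $d\ge2$, and also if $d=1$ and $L\le\sqrt n/\log n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i): We have $\rho^\circ_t(\varphi)=\sum_{k\in\Z^d}\hat\varphi(-k)\hat\rho^\circ_t(k)$, with rapidly decaying coefficients.
Hence, with the normalized cumulants $K$ of Section~\ref{sec:kolmogorov},
\[
\kappa(X^\circ_1,\dots,X^\circ_m)=N^{1-m/2}\sum_{k_1,\dots,k_m}K^\circ\big(\{(k_1,t_1),\dots,(k_m,t_m)\}\big)\prod_{i=1}^m\hat\varphi_i(-k_i).
\]
The claims follow from Propositions~\ref{prop:uniform} and~\ref{prop:error}.

(ii): For polynomials this follows from (i), because the moments of $X^\circ$ are polynomials in its cumulants of order at least two.
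For Schwartz functions it suffices, by Fourier inversion, to prove for $\xi\in\R^m$ that
\begin{equation}\label{eq:char}
\big|\EE e^{i\xi\cdot X^\rp}-\EE e^{i\xi\cdot X^\rs}\big|\le C(1+|\xi|)^{8/\gamma}\big(\delta+N^{-1/2}\epsilon\big).
\end{equation}
Let $J$ be the largest even integer not exceeding $n^{\gamma/2}$, and let $\kappa^\circ_\ell$ be the $\ell$-th cumulant of $\xi\cdot X^\circ$.
By Proposition~\ref{prop:uniform}.(i) there is a constant $C_0$ such that $|\kappa^\circ_\ell|\le\ell!\,N(C_0|\xi|/\sqrt N)^\ell$ for $2\le\ell\le J$.
If $4(eC_0|\xi|)^2>J$, then $|\xi|^{8/\gamma}\ge n^2/C$, and \eqref{eq:char} holds because $n^{-2}\le C\delta$.
Otherwise $eC_0|\xi|\le\sqrt N/2$, and $f^\circ(z)=\sum_{\ell=2}^J\kappa^\circ_\ell z^\ell/\ell!$ satisfies $|f^\circ(z)|\le2(eC_0|\xi|)^2\le J/2$ for $|z|=e$.
Lemma~\ref{lem:char} gives $|\EE e^{i\xi\cdot X^\circ}-e^{f^\circ(i)}|\le3e^{-J/2}$, and in particular $|e^{f^\circ(i)}|\le4$.
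The left-hand side of \eqref{eq:char} is therefore at most $6e^{-J/2}+4|f^\rp(i)-f^\rs(i)|$.
Using (i) for $\ell\le5$ and the bound on $\kappa_\ell^\circ$ for $\ell\ge6$, we get
\[
|f^\rp(i)-f^\rs(i)|\le C(1+|\xi|)^5\big(\delta+N^{-1/2}\epsilon\big)+C|\xi|^6N^{-2}.
\]
As $N^{-2}+e^{-J/2}\le C\delta$, this proves \eqref{eq:char}.
\end{proof}

\subsection{Convergence rate and regularity of the correlations}

As in \cite{hm}, the proof uses two spaces.
Errors are measured in a large space, where cumulants of Fourier modes may grow polynomially in each frequency.
A-priori bounds hold in a small space, where they decay rapidly in the sum of the frequencies.
There is no decay in the individual frequencies of the particle system, since it resembles white noise on small scales.
The retained high modes therefore affect the noise coefficient, which is the reason for the factor $c$.

\begin{example}
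Let $u_0\equiv z$ be constant.
Then $\rho^\rs_0(x)$ has mean $z$ and, by Parseval's identity on $\TT_n$, variance $\chi(z)M/N$.
Thus $\EE\chi(\rho^\rs_0(x))=(1-M/N)\chi(z)$, whereas $\frac12\EE(\eta_0(x)-\eta_0(x'))^2=\chi(z)$ for neighbors $x,x'$.
The factor $c$ removes this discrepancy.
Proposition~\ref{prop:noise} shows that the same factor works at later times, out of equilibrium, and inside cumulants of every order.
\end{example}

Equation~\eqref{eq:spde} differs from the one in \cite{dfg}: it contains the factor $c$, and the cutoff acts after the multiplication by $\sigma$.
We make no claim about the latter equation.

\subsection{Sharpness of the rate}

The rate $\delta$ is attained by quadratic test functions.
Thus the weak rate of Theorem~\ref{thm:main} is optimal for $d\ge2$, and for $d=1$ and $L\le\sqrt n/\log n$.
We do not know the optimal rate for larger $L$ in dimension one, and we do not claim that $\epsilon$ is optimal for the higher cumulants.

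\begin{proposition}\label{prop:sharp}
In the setting of Theorem~\ref{thm:main}, let $u_0$ be non-constant.
Then there are $m$, $\varphi_i$, $t_i$, and a quadratic polynomial $\phi$ such that $|\EE\phi(X^\rp)-\EE\phi(X^\rs)|\ge\delta/C$ for all large $n$.
\end{proposition}

\begin{proof}
With the test functions $\cos(2\pi x_1)$ and $\sin(2\pi x_1)$, the real part of $K^\circ(\{(e_1,T),(-e_1,t)\})$ has the form $\EE\phi(X^\circ)$ with $\phi$ quadratic.

If $d\ge3$, take $t=0$.
The quantity equals $e^{-\mu^\circ(e_1)T}N^{-1}\sum_x\chi(u_0(x))$, where $\mu^\rs(e_1)=4\pi^2$ and $\mu^\rp(e_1)=4n^2\sin^2(\pi/n)$.
These two rates differ by an amount of order $n^{-2}\asymp\delta$.

If $d\le2$, take $t=T$, and let $u$ solve the heat equation started at $u_0$.
By Proposition~\ref{prop:error}.(ii) and \eqref{eq:Gamma} with $p=0$, the difference $K^\rp-K^\rs$ equals
\[
\frac{16\pi^2}N\sum_{k\in\KK}\big(1-\psi(k/L)^2\big)\int_0^T\!\!\int_0^se^{-8\pi^2(T-s)}e^{-8\pi^2|k|^2(s-r)}\|\nabla u_r\|_{L^2}^2\dd r\dd s+O(n^{-2}).
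\]
All summands are nonnegative, and $\|\nabla u_r\|_{L^2}$ is bounded below on $[0,T]$.
The modes $|k|>L$ alone contribute at least $\delta/C$, and $n^{-2}=o(\delta)$ for $d\le2$.
\end{proof}

\section{Error analysis}

The goal of this section is Proposition~\ref{prop:error}, which compares the cumulants of the Fourier modes in the two models.
Most steps apply to both models at once.

\subsection{Setting}\label{sec:setting}

We keep the assumptions of Theorem~\ref{thm:main}, take $n$ large, and let $u$ solve $\partial_tu=\Delta u$ with initial value $u_0$.
A statement without superscript $\rp$ or $\rs$ refers to both models, with the following coefficients for $j\in\{1,\dots,d\}$ and $k,l,p\in\Z^d$:
\[
\begin{array}{lll}
\toprule
&\text{particle system}&\text{stochastic equation}\\\midrule
b_j(k)&2n\sin(\pi k_j/n)&2\pi k_j\psi(k/L)\\
\mu(k)&\sum_jb_j(k)^2&4\pi^2|k|^2\\
w_j(k,l)&\cos(\pi(k_j-l_j)/n)&\mathbf 1_{|k|\le L}\\
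\omega(k,l)&1&\psi(k/L)\psi(l/L)\\
\hat q_{j,s}(p)&\frac1{2N}\sum_x\big(\eta_s(x)-\eta_s(x+\frac{e_j}n)\big)^2e^{-2\pi ip\cdot(x+\frac{e_j}{2n})}&\widehat{\sigma(\rho_s)^2}(p)\\
h_s&0&c\max\{-\chi(\rho_s),0\}\\\bottomrule
\end{array}
\]
For the particle system we read $M=0$ and $c=1$.
In both models $c\le2$.

A \emph{leg} is a pair $a=(k_a,t_a)\in\Z^d\times[0,T]$.
The letter $A$ denotes a finite labeled family of legs, and $k_A=\sum_{a\in A}k_a$.
For an expression depending on $A$ and a frequency $p$, the symbol $O_*(x)$ stands for a quantity bounded by
\[
Cx\Big(1+|p|+\sum_{a\in A}|k_a|\Big)^C,
\]
where $C$ may depend on $|A|$.
Dependence on a summation variable $k$ is always displayed.

\begin{lemma}\label{lem:coeff}
Let $p\in\Z^d$, and for $k\in\KK$ write $l=p-k$.
\begin{enumerate}
\item $\hat q_{j,s}(p)=c\,w_j(p,0)\hat\rho_s(p)-c\sum_{k\in\KK}w_j(k,l)\hat\rho_s(k)\hat\rho_s(l)+\hat h_s(p)$.
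\item $\sum_jb_j(p)^2\le\mu(p)\le4\pi^2|p|^2$, and $\mu(k)\ge16|k|^2$ for $k\in\KK$. Moreover $|\mu(p)-4\pi^2|p|^2|\le C|p|^4n^{-2}$, and both $b_j(p)-2\pi p_j$ and $\psi(p/L)-1$ are $O_*(n^{-2})$.
\item $\frac cN\sum_{k\in\KK}|w_j(k,l)|\le\frac34$.
\item $(w_j(k,l)-1)\,\omega(k,l)=O_*(\jb k^2n^{-2})$, and
\[
\omega(k,l)\big(\mu(k)+\mu(l)\big)+2\sum_jb_j(k)b_j(l)=4\pi^2|p|^2\omega(k,l)+O_*(\jb k^2n^{-2}).
\]
\item The number $\Lambda(p)=\frac1N\big(M-\sum_{k\in\KK}w_j(k,l)\omega(k,l)\big)$ vanishes for the particle system. For the equation it is $O_*(L^{d-2}/N)$, and $\Lambda(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): For the equation, $\sigma(\rho)^2=c\rho-c\rho^2+h$, and $\hat\rho$ is supported in $\{|k|\le L\}\subseteq\KK$.
For the particles, $\frac12(\eta(x)-\eta(x'))^2=\frac12(\eta(x)+\eta(x'))-\eta(x)\eta(x')$.
Expand either factor of the product as $\eta(x)=\sum_{k\in\KK}\hat\rho(k)e^{2\pi ik\cdot x}$, and average the two resulting formulas.

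(ii): These are elementary bounds on the sine, together with $|\psi(p/L)-1|\le(2|p|/L)^{2/\gamma}\le C|p|^{2/\gamma}n^{-2}$.

(iii), (v): For the particles, $w_j(k,l)=\cos(\pi(2k_j-p_j)/n)$ has mean $0$ and mean square $1/2$ over $k\in\KK$, and $1/\sqrt2<3/4$.
For the equation, there are at most $(3L)^d=o(N)$ modes with $|k|\le L$, and
\[
N\Lambda(p)=\frac12\sum_{k\in\Z^d}\big(\psi(k/L)-\psi((k-p)/L)\big)^2\le C|p|^2L^{d-2}.
\]

(iv): For the equation both error terms vanish.
For the particles use $|1-\cos x|\le x^2$ and note that the left-hand side of the displayed identity is
\[
\sum_j\big(b_j(k)+b_j(l)\big)^2=\sum_j16n^2\sin^2\Big(\frac{\pi p_j}{2n}\Big)\cos^2\Big(\frac{\pi(k_j-l_j)}{2n}\Big).\qedhere
\]
\end{proof}

\subsection{Existence of solutions and excursions from the unit interval}

The term $h$ records the excursions of $\rho^\rs$ from $[0,1]$.
They are so rare that they do not affect cumulants, even of polynomially large order.

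\begin{lemma}\label{lem:existence}
Equation~\eqref{eq:spde} has a weak solution, and every weak solution has finite moments of all orders.
Moreover, for all $p\in\Z^d$, $s\in[0,T]$, and families $A$ with $|A|\le n^{\gamma/2}$,
\[
N^{|A|}\big|\kappa\big(\hat h_s(p),\ \hat\rho^\rs_{t_a}(k_a):a\in A\big)\big|\le\exp(-n^\gamma/C).
\]
\end{lemma}

\begin{proof}
After the substitution $e^{-t\Delta}\rho^\rs_t$, the equation is a finite-dimensional driftless equation with bounded continuous diffusion matrix on $[0,T]$.
Such equations have weak solutions \cite[Chapter~6]{sv}.

Let $P_t$ be the convolution kernel of $e^{t\Delta}R$.
Then $\rho^\rs_t(x)$ is the sum of an initial term distributed as $N^{-1}\sum_y\eta_0(y)P_t(x-y)$ and a stochastic integral.
By Parseval's identity on $\TT_n$, the squared coefficients of the initial term sum to at most $M/N$.
The quadratic variation of the stochastic integral is at most $\frac c{2N}\int_0^t\|\nabla P_r\|_{L^2}^2\dd r\le\frac M{2N}$.
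Hoeffding's lemma and the exponential martingale give
\[
\EE\exp\big(\theta(\rho^\rs_t(x)-\EE\rho^\rs_t(x))\big)\le\exp(\theta^2M/N),\qquad\theta\in\R.
\]
Next, $|\EE\rho^\rs_t(x)-u_t(x)|\le2\sum_{|k|>L/2}|\hat u_0(k)|\to0$, the function $u$ stays in a compact subset of $(0,1)$, and $N/M\ge n^\gamma/C$.
Hence $\|\hat h_s(p)\|_{L^2(\Omega)}\le C\exp(-n^\gamma/C)$, and $\|\hat\rho^\rs_t(k)\|_{L^r(\Omega)}\le C$ for $r\le N/M$.

Let $m=|A|+1$.
The cumulant is a sum over at most $m^m$ partitions of products of moments, with coefficients bounded by $m^m$.
By H\"older's inequality the left-hand side of the claim is at most $(CNm^2)^m\exp(-n^\gamma/C)$.
The logarithm of the prefactor is $O(n^{\gamma/2}\log n)$.
\end{proof}

\subsection{Kolmogorov's equation for cumulants}\label{sec:kolmogorov}

For a family $A$ and a leg $a$, define
\[
S_A(s)=\exp\Big(-\sum_{a\in A}\mu(k_a)(t_a-s)^+\Big),\quad
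Y^a_s=S_{\{a\}}(s)\hat\rho_{s\wedge t_a}(k_a),\quad
b^a_j(s)=\mathbf 1_{s<t_a}S_{\{a\}}(s)b_j(k_a),
\]
and the normalized cumulants
\[
K_s(A)=N^{|A|-1}\kappa(Y^a_s:a\in A),\qquad
g_{j,s}(p;A)=N^{|A|}\kappa\big(\hat q_{j,s}(p),\ Y^a_s:a\in A\big).
\]
We put $K(A)=K_T(A)=N^{|A|-1}\kappa(\hat\rho_{t_a}(k_a):a\in A)$.
Then
\begin{equation}\label{eq:frozen}
K_s(A)=S_A(s)\,K\big(\{(k_a,t_a\wedge s):a\in A\}\big).
\end{equation}
We write $K_s(k;A)$ and $K_s(k,l;A)$ for $K_s$ of the family $A$ enlarged by the leg $(k,s)$, respectively by the legs $(k,s)$ and $(l,s)$.
The next lemma shows that the noise enters the evolution of $K$ through $g$, up to a jump correction.

\begin{lemma}\label{lem:kolmogorov}
For every nonempty family $A$, the function $s\mapsto K_s(A)$ is absolutely continuous, and:
\begin{enumerate}
\item For almost every $s$,
\begin{equation}\label{eq:hierarchy}
\partial_sK_s(A)=-2\sum_{\{a,a'\}\subseteq A}\sum_jb^a_jb^{a'}_j\,g_{j,s}\big(k_a+k_{a'};A\setminus\{a,a'\}\big)+\cJ_s(A).
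\end{equation}
Here $\cJ=0$ for the equation, and for the particle system
\[
|\cJ_s(A)|\le2\sum_{B\subseteq A,\,|B|\ge3}\sum_jn^{2-|B|}\Big(|g_{j,s}(k_B;A\setminus B)|+|K_s(k_B;A\setminus B)|\Big)\prod_{a\in B}|b^a_j|.
\]
\item $K^\rp_0(A)=S_A(0)\,N^{-1}\sum_{x\in\TT_n}\beta_{|A|}(u_0(x))e^{-2\pi ik_A\cdot x}$. The same formula holds for $K^\rs_0(A)$ with the additional factor $\prod_{a\in A}\psi(k_a/L)$.
\item For every $A$, possibly empty, and with $l=p-k$,
\begin{multline*}
g_{j,s}(p;A)=c\,w_j(p,0)K_s(p;A)-c\sum_{k\in\KK}w_j(k,l)\sum_{A_1\sqcup A_2=A}K_s(k;A_1)K_s(l;A_2)\\
-\frac cN\sum_{k\in\KK}w_j(k,l)K_s(k,l;A)+N^{|A|}\kappa\big(\hat h_s(p),\ Y^a_s:a\in A\big).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
(i): In both models $\hat\rho(k)$ has drift $-\mu(k)\hat\rho(k)$, so each $Y^a$ is a martingale.
For the equation, It\^o's formula gives the hypothesis of Lemma~\ref{lem:cumulants} with
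\begin{equation}\label{eq:bracket}
V^{\{a,a'\}}=-\frac2N\sum_jb^a_jb^{a'}_j\,\hat q_j(k_a+k_{a'})
\end{equation}
and $V^B=0$ for $|B|\ge3$.
For the particles, an exchange between $x$ and $x'=x+e_j/n$ changes $Y^a$ by
\[
-\frac i{nN}\,b^a_j\,\big(\eta(x)-\eta(x')\big)\,e^{-2\pi ik_a\cdot(x+\frac{e_j}{2n})}.
\]
By Dynkin's formula the hypothesis of Lemma~\ref{lem:cumulants} holds with
\[
V^B=(-i)^{|B|}n^{2-|B|}N^{1-|B|}\sum_j\Big(\prod_{a\in B}b^a_j\Big)\frac1N\sum_x\big(\eta(x)-\eta(x')\big)^{|B|}e^{-2\pi ik_B\cdot(x+\frac{e_j}{2n})}.
\]
The last average is $2\hat q_j(k_B)$ if $|B|$ is even, and $-2i\sin(\pi(k_B)_j/n)\hat\rho(k_B)$ if $|B|$ is odd.
In particular \eqref{eq:bracket} holds again, and Lemma~\ref{lem:cumulants} gives (i).

(ii) follows from the independence of the variables $\eta_0(x)$.
(iii) follows from Lemma~\ref{lem:coeff}.(i) and the product formula of Lemma~\ref{lem:cumulants}.
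\end{proof}

Taking $|A|=1$ and using Lemma~\ref{lem:coeff}.(ii) and the smoothness of $u_0$, we obtain
\begin{equation}\label{eq:mean}
\EE\hat\rho_s(p)=\hat u_s(p)+O_*(n^{-2}).
\end{equation}
The part of $g$ which is determined by cumulants with at most $|A|+1$ legs will be compared with
\begin{equation}\label{eq:tree}
\cT_s(p;A)=K_s(p;A)-\sum_{k\in\KK}\sum_{A_1\sqcup A_2=A}K_s(k;A_1)K_s(p-k;A_2).
\end{equation}

\subsection{Uniform bounds on the cumulants}

We now show that both models preserve decay in the total frequency.
Part~(i) is the a-priori bound, and the other parts are the forms in which we use it.

\begin{proposition}\label{prop:uniform}
Let $\alpha\ge0$.
\begin{enumerate}
\item There is $C$ such that $|K(A)|\le C^{m}m!\,\jb{k_A}_n^{-\alpha}$ whenever $1\le m=|A|\le n^{\gamma/2}$.
\item $\sum_{k\in\KK}\jb k^\alpha|K_s(p\pm k;A)|=O_*(1)$.
\item For fixed $|A|$, the function $g_{j,s}(p;A)$ is bounded by a constant, and $\cT_s(p;A)$ and $\partial_s\cT_s(p;A)$ are $O_*(1)$.
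\end{enumerate}
\end{proposition}

\begin{proof}
(i): We may assume that $\alpha$ is an integer, and we treat the models separately.

\emph{Step 1: the particle system.}
Let $Z(v,\lambda)$ be the function of Lemma~\ref{lem:zeros} for the times $t_a$.
It has no zeros on the convex domain $\|v\|_\infty<2$, $\sum_a\|\lambda_a\|_\infty<\log\frac32$, and there $|Z|\le8^N$ and $Z(v,0)=1$.
So it has a holomorphic logarithm vanishing at $\lambda=0$.
The Borel--Carath\'eodory inequality on complex lines through $\lambda=0$ gives $|\log Z|\le CN$ for $\sum_a\|\lambda_a\|_\infty\le\frac12\log\frac32$.
Put $\lambda_a(x)=\theta_ae^{-2\pi ik_a\cdot x}$ and
\[
\Phi(v)=\frac1N\Big(\prod_{a\in A}\partial_{\theta_a}\Big)\log Z(v,\lambda)\Big|_{\theta=0}.
\]
Then $\Phi(u_0)=K^\rp(A)$.
Cauchy's estimate with radii $\frac1{2m}\log\frac32$ gives $|\Phi(v)|\le C^mm!$ for $\|v\|_\infty<2$.

By Cauchy's estimate in $v$, the Fr\'echet derivatives of $\Phi$ with respect to $\|\cdot\|_\infty$ of order at most $\alpha$ are bounded by $C^mm!$ on the unit ball.
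By the chain rule, so are the derivatives of order at most $\alpha$ of the function $\Psi(y)=\Phi(u_0(\cdot+y))$ on $\TT$.
Translation invariance of the dynamics gives $\Psi(y)=e^{2\pi ik_A\cdot y}\Psi(0)$ for $y\in\TT_n$.
Taking $\alpha$-fold differences with step $e_j/n$ yields
\[
\big|e^{2\pi i(k_A)_j/n}-1\big|^\alpha\,|\Psi(0)|\le n^{-\alpha}C^mm!.
\]
Since $|e^{2\pi ir/n}-1|\ge4\operatorname{dist}(r,n\Z)/n$, the claim follows.

\emph{Step 2: the equation.}
Let $k_m(P)$ be the supremum of $|K^\rs(A)|$ over all $A$ with $|A|=m$ and $k_A=P$.
It is finite, and it vanishes unless $|P|\le mL$, in which case $P\in\KK$.
Let $x_m=\sum_P\jb P^\alpha k_m(P)$.

The norm $\|f\|=\sum_P\jb P^\alpha|\hat f(P)|$ is submultiplicative.
Therefore the series $\sum_m\beta_m(u_0)z^m/m!=\log(1+u_0(e^z-1))$ converges in this norm for small $z$, and $\|\beta_m(u_0)\|\le C^mm!$.
The Fourier coefficient on $\TT_n$ of a function $f$ at $P\in\KK$ is $\sum_{P'\in P+n\Z^d}\hat f(P')$, and $|P'|\ge|P|$.
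By Lemma~\ref{lem:kolmogorov}.(ii), the initial term $K^\rs_0$ thus contributes at most $C^mm!$ to $x_m$.

Let $|A|=m\ge2$, $k_A=P$, and $A'=A\setminus\{a,a'\}$.
By Lemma~\ref{lem:kolmogorov}.(iii), \eqref{eq:frozen}, and Lemma~\ref{lem:existence}, the term $|g_{j,s}(k_a+k_{a'};A')|$ is at most $S_{A'}(s)$ times
\[
2k_{m-1}(P)+2\sum_{i=1}^{m-1}\binom{m-2}{i-1}(k_i*k_{m-i})(P)+\frac{2(3L)^d}Nk_m(P)+e^{-n^\gamma/C}.
\]
Moreover, by Lemma~\ref{lem:coeff}.(ii),
\[
\int_0^T2\sum_{\{a,a'\}}\sum_j|b^a_jb^{a'}_j|\,S_{A'}\dd s
\le(m-1)\int_0^TS_A(s)\sum_{a\in A}\mu(k_a)\mathbf 1_{s<t_a}\dd s\le m-1,
\]
because the last integrand is $\partial_sS_A$.
Integrating \eqref{eq:hierarchy} and summing over $|P|\le mL$ gives
\[
x_m\le C^mm!+2(m-1)\Big(x_{m-1}+\sum_{i=1}^{m-1}\binom{m-2}{i-1}x_ix_{m-i}+\frac{(3L)^d}Nx_m\Big).
\]
For $m\le n^{\gamma/2}$ the coefficient of $x_m$ on the right is at most $1/2$.
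Hence $y_m=x_m/(m-1)!$ satisfies $y_1\le C$ and $y_m\le C^m+4y_{m-1}+4\sum_{i=1}^{m-1}y_iy_{m-i}$.
Comparison with the Catalan recursion gives $y_m\le C^m$, and the claim follows from $\jb P_n\le\jb P$.

(ii): For $k\in\KK$ we have $\jb k=\jb k_n\le\jb{p\pm k+k_A}_n\jb{p+k_A}$.
Apply \eqref{eq:frozen} and (i) with $\alpha+d+1$, and use that $\sum_{k\in\KK}\jb{P\pm k}_n^{-d-1}\le C$ uniformly in $P$.

(iii): The last sum also shows that all terms in Lemma~\ref{lem:kolmogorov}.(iii) and in \eqref{eq:tree} are bounded.
As $K_s(p;A)=e^{\mu(p)(T-s)}K_s(A\cup\{(p,T)\})$, equation \eqref{eq:hierarchy} holds for $K_s(p;A)$ with the additional term $-\mu(p)K_s(p;A)$.
In it the new leg has coefficient $b_j(p)$, and it appears as $(p,s)$ wherever it is an argument of $g$ or $K$.
Thus $\partial_sK_s(p;A)=O_*(1)$.
When a product in \eqref{eq:tree} is differentiated, the polynomial growth in $k$ of the differentiated factor is absorbed by the other factor through (ii).
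\end{proof}

\subsection{Renormalization of the noise coefficient}

The sum $\frac cN\sum_kw_jK_s(k,l;A)$ in Lemma~\ref{lem:kolmogorov}.(iii) is the obstacle to closing the hierarchy.
For the particle system the a-priori bound shows only that it is of order one.
The following lemma reduces its evaluation to finding an approximate solution of a linear system.

\begin{lemma}\label{lem:stability}
Fix $p$ and $A$, and for $k\in\KK$ write $l=p-k$, $\nu_k=\mu(k)+\mu(l)$, $G_k(s)=K_s(k,l;A)$, $g_j=g_{j,\cdot}(p;A)$, and $\cT=\cT_\cdot(p;A)$.
Let $\tilde g$ and $\tilde G_k$ be absolutely continuous functions on $[0,T]$, and let
\[
U_j=c\cT-\frac cN\sum_{k\in\KK}w_j(k,l)\tilde G_k-\tilde g,
\qquad
V_k=\partial_s\tilde G_k+\nu_k\tilde G_k+2\sum_jb_j(k)b_j(l)\tilde g.
\]
Then
\[
\max_j\|g_j-\tilde g\|_1\le4\max_j\|U_j\|_1+\frac CN\sum_{k\in\KK}\frac{|G_k(0)-\tilde G_k(0)|+\|V_k\|_1}{\jb k^2}+O_*\big(n^{-2}+\epsilon\mathbf 1_{A\ne\emptyset}\big).
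\]
\end{lemma}

\begin{proof}
In the first line of Lemma~\ref{lem:kolmogorov}.(iii) the weights $w_j$ may be replaced by $1$.
This is exact for the equation.
For the particles it costs $O_*(n^{-2})$ by Lemma~\ref{lem:coeff}.(iv) and Proposition~\ref{prop:uniform}.(ii).
With Lemma~\ref{lem:existence} we obtain
\begin{equation}\label{eq:loop}
g_j-\tilde g=U_j-\frac cN\sum_{k\in\KK}w_j(k,l)(G_k-\tilde G_k)+O_*(n^{-2}).
\end{equation}
Next apply \eqref{eq:hierarchy} with two additional legs, as in the proof of Proposition~\ref{prop:uniform}.(iii):
\[
\partial_sG_k=-\nu_kG_k-2\sum_jb_j(k)b_j(l)g_j+F_k.
\]
Here $F_k$ collects the terms whose pair $\{a,a'\}$ or set $B$ contains a leg of $A$, so $F_k=0$ if $A=\emptyset$.
Each such term has at most one of the factors $b_j(k)$, $b_j(l)$, except for jump terms with both factors.
Those carry an additional $n^{-1}$, and $|b^\rp_j|\le2n$.
Since $g$ and $K$ are bounded, $F_k=O_*(\jb k)$.

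The difference $D_k=G_k-\tilde G_k$ solves
\[
\partial_sD_k=-\nu_kD_k-2\sum_jb_j(k)b_j(l)(g_j-\tilde g)+F_k-V_k.
\]
By Lemma~\ref{lem:coeff}.(ii) we have $2\sum_j|b_j(k)b_j(l)|\le\nu_k$ and $\int_0^Te^{-\nu_ks}\dd s\le C\jb k^{-2}$.
Young's inequality gives
\[
\|D_k\|_1\le\max_j\|g_j-\tilde g\|_1+C\jb k^{-2}\big(|D_k(0)|+\|V_k\|_1+\|F_k\|_1\big).
\]
Insert this into \eqref{eq:loop}.
By Lemma~\ref{lem:coeff}.(iii), the term $\max_j\|g_j-\tilde g\|_1$ appears on the right with a factor at most $3/4$ and can be absorbed.
The terms $F_k$ contribute $O_*(N^{-1}\sum_k\jb k^{-1})=O_*(\epsilon)$.
\end{proof}

We apply the lemma twice.
The first application closes the hierarchy for all cumulants.
The second identifies the next term for $A=\emptyset$, which is
\begin{equation}\label{eq:Gamma}
\Gamma_s(p)=\frac2N\sum_{k\in\KK}\omega(k,l)I_k(s)+\Lambda(p)\widehat{\chi(u_s)}(p),
\qquad
I_k(s)=\int_0^se^{-4\pi^2(|k|^2+|l|^2)(s-r)}\widehat{|\nabla u_r|^2}(p)\dd r,
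\end{equation}
where again $l=p-k$.

\begin{proposition}\label{prop:noise}
In both models and for each $j$:
\begin{enumerate}
\item $\|g_{j,\cdot}(p;A)-\cT_\cdot(p;A)\|_1=O_*(\epsilon)$.
\item $\|g_{j,\cdot}(p;\emptyset)-\widehat{\chi(u_\cdot)}(p)-\Gamma_\cdot(p)\|_1=O_*(n^{-2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We abbreviate $\omega_k=\omega(k,l)$ and $\Lambda=\Lambda(p)$, and we use that $1/c=1-M/N$.

(i): Take $\tilde g=\cT$ and $\tilde G_k=\omega_k\cT$ in Lemma~\ref{lem:stability}.
Then $U_j=c\Lambda\cT$, which is $O_*(\epsilon)$ by Lemma~\ref{lem:coeff}.(v).
By Lemma~\ref{lem:coeff}.(iv) and Proposition~\ref{prop:uniform}, both $V_k$ and $G_k(0)-\tilde G_k(0)$ are $O_*(1)$, uniformly in $k\in\KK$.
Finally $N^{-1}\sum_k\jb k^{-2}\le\epsilon$.

(ii): Write $\chi_s=\widehat{\chi(u_s)}(p)$ and $\theta_s=\widehat{|\nabla u_s|^2}(p)$.
The identity $(\partial_t-\Delta)\chi(u)=2|\nabla u|^2$ means that $(\partial_s+4\pi^2|p|^2)\chi_s=2\theta_s$.
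From \eqref{eq:mean} and Proposition~\ref{prop:uniform}.(ii) we get $\cT=\chi+O_*(n^{-2})$.
As $\theta$ is continuously differentiable, uniformly in $p$, we have $\sup_s|I_k|+\|\partial_sI_k\|_1\le C\jb k^{-2}$.
In every dimension $N^{-1}\sum_k\jb k^{-2}\le C/n$ and $\Lambda=O_*(n^{-1})$.
Hence
\[
\sup_s|\Gamma_s|+\|\partial_s\Gamma\|_1=O_*(n^{-1}).
\]
Take $\tilde g=\chi+\Gamma$ and $\tilde G_k=\omega_k(\tilde g-2I_k)$.
By the definition of $\Gamma$ and Lemma~\ref{lem:coeff}.(iv),
\[
\frac1cU_j=\cT-\chi+\Lambda\Gamma+\frac2N\sum_{k\in\KK}\big(w_j(k,l)-1\big)\omega_kI_k=O_*(n^{-2}).
\]
Let $\bar\nu_k=4\pi^2(|k|^2+|l|^2)$, so that $\partial_sI_k=\theta-\bar\nu_kI_k$ and $\bar\nu_k-\nu_k=O_*(\jb k^4n^{-2})$.
By Lemma~\ref{lem:coeff}.(iv),
\begin{align*}
V_k&=\omega_k\big((\partial_s+4\pi^2|p|^2)\tilde g-2\theta+2(\bar\nu_k-\nu_k)I_k\big)+O_*(\jb k^2n^{-2})\\
&=\omega_k(\partial_s+4\pi^2|p|^2)\Gamma+O_*(\jb k^2n^{-2}).
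\end{align*}
Thus $\|V_k\|_1=O_*(n^{-1}+\jb k^2n^{-2})$.
By Lemma~\ref{lem:kolmogorov}.(ii), $G_k(0)=\omega_k(\chi_0+O_*(n^{-2}))$, and so $G_k(0)-\tilde G_k(0)=O_*(n^{-1})$.
All terms on the right-hand side of Lemma~\ref{lem:stability} are therefore $O_*(n^{-2})$.
\end{proof}

\subsection{Weak error}

By the preceding results, the two models satisfy the same closed hierarchy up to small errors.
It remains to propagate these errors.

\begin{proposition}\label{prop:error}
The cumulants of the two models compare as follows.
\begin{enumerate}
\item $K^\rp(A)-K^\rs(A)=O_*(\epsilon)$ for every nonempty $A$.
\item If $A=\{a,a'\}$, then
\[
K^\rp(A)-K^\rs(A)=-8\pi^2\,k_a\cdot k_{a'}\int_0^{t_a\wedge t_{a'}}S^\rs_A(s)\,\big(\Gamma^\rp_s-\Gamma^\rs_s\big)(k_A)\dd s+O_*(n^{-2}),
\]
and this is $O_*(\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:coeff}.(ii) and~\ref{lem:kolmogorov}.(ii), the quantities $S_A(s)$, $b^a_j(s)$, and $K_0(A)$ of the two models differ by $O_*(n^{-2})$.

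(i): We use induction on $|A|$.
The case $|A|=1$ is \eqref{eq:mean}.
Let $|A|\ge2$.
By Proposition~\ref{prop:uniform}, $\cJ_s(A)=O_*(n^{-1})$, and $n^{-1}\le C\epsilon$.
Integrating \eqref{eq:hierarchy} and using Proposition~\ref{prop:noise}.(i) gives, in both models,
\begin{equation}\label{eq:closed}
K(A)=K_0(A)-2\sum_{\{a,a'\}\subseteq A}\sum_j\int_0^Tb^a_jb^{a'}_j\,\cT_s\big(k_a+k_{a'};A\setminus\{a,a'\}\big)\dd s+O_*(\epsilon).
\end{equation}
It thus suffices to show that $\cT^\rp_s(p;A')-\cT^\rs_s(p;A')=O_*(\epsilon)$ whenever $|A'|=|A|-2$.
Each cumulant in \eqref{eq:tree} then has at most $|A|-1$ legs.
By \eqref{eq:frozen} and the induction hypothesis, its two versions differ by $\epsilon$ times a polynomial in the frequencies, including $k$.
In the difference of two products, the growth in $k$ is absorbed by the remaining factor through Proposition~\ref{prop:uniform}.(ii).

(ii): Now $\cJ=0$, and the formula follows from \eqref{eq:hierarchy} and Proposition~\ref{prop:noise}.(ii).
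It remains to bound
\[
\Gamma^\rp_s(p)-\Gamma^\rs_s(p)=\frac2N\sum_{k\in\KK}\big(1-\psi(k/L)\psi(l/L)\big)I_k(s)-\Lambda^\rs(p)\widehat{\chi(u_s)}(p).
\]
The last term is $O_*(L^{d-2}/N)=O_*(\delta)$.
If $|p|\le L/4$, only modes with $|k|>L/4$ contribute to the sum, which is therefore at most $C\delta$.
If $|p|>L/4$, the sum is at most $C\le C|p|^{2/\gamma}n^{-2}=O_*(\delta)$.
\end{proof}

\section{Examples}

The two examples below concern quantities which the Gaussian limit does not see.

\subsection{Skewness in equilibrium}

Already in equilibrium, the nonlinearity of the noise is needed to keep the third moment correct.
A linear equation loses it even when it is given the correct non-Gaussian initial value.

\begin{proposition}\label{prop:skew}
In the setting of Theorem~\ref{thm:main}, let $u_0\equiv z\ne1/2$, $m=1$, $t_1=t>0$, and $\varphi_1(x)=\cos(2\pi x_1)+\cos(4\pi x_1)$, and let $\varsigma=\frac34z(1-z)(1-2z)$.
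Then for large $n$:
\begin{enumerate}
\item $\EE(X^\rp)^3=\varsigma N^{-1/2}$ and $\EE(X^\rs)^3=\varsigma N^{-1/2}(1+O(\epsilon))$.
\item If $\sigma(\rho^\rs_t)$ in \eqref{eq:spde} is replaced by a bounded deterministic function of time and space, then the third moment is $\varsigma e^{-24\pi^2t}N^{-1/2}$.
\end{enumerate}
In particular, every such linear equation and every centered Gaussian approximation has a weak error of order at least $N^{-1/2}$.
\end{proposition}

\begin{proof}
(i): The product measure is invariant, so $\EE(X^\rp)^3=N^{-1/2}\beta_3(z)N^{-1}\sum_x\varphi_1(x)^3$.
We have $\beta_3(z)=z(1-z)(1-2z)$, and the lattice average equals $\int\varphi_1^3=3/4$.
The second formula follows from Theorem~\ref{thm:main}.(i).

(ii): The stochastic integral is now Gaussian and independent of the initial value, so it does not contribute to the third cumulant.
The initial value gives the expression in (i) with $\varphi_1$ replaced by $e^{t\Delta}\varphi_1$, and $\int(e^{t\Delta}\varphi_1)^3=\frac34e^{-24\pi^2t}$.
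\end{proof}

\subsection{Cumulants of macroscopic fluctuation theory}

Macroscopic fluctuation theory \cite{mft} predicts the limits of the normalized cumulants.
They are obtained by expanding in powers of $\lambda$ the Hamilton--Jacobi equation
\[
\partial_tF=\int_\TT\Big(\frac{\delta F}{\delta\lambda}\Delta\lambda+\chi\Big(\frac{\delta F}{\delta\lambda}\Big)|\nabla\lambda|^2\Big)\dd x.
\]
In Fourier variables and for several times, this expansion is the recursion
\begin{multline}\label{eq:mft}
K^\infty(A)=S^\rs_A(0)\,\widehat{\beta_{|A|}(u_0)}(k_A)\\
-8\pi^2\sum_{\{a,a'\}\subseteq A}k_a\cdot k_{a'}\int_0^{t_a\wedge t_{a'}}S^\rs_{\{a,a'\}}(s)\,\cT^\infty_s\big(k_a+k_{a'};A\setminus\{a,a'\}\big)\dd s.
\end{multline}
Here $\cT^\infty$ is defined from $K^\infty$ by \eqref{eq:frozen} and \eqref{eq:tree}, with $S=S^\rs$ and with the sum taken over all $k\in\Z^d$.
Our estimates confirm the prediction with a rate.

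\begin{proposition}
The recursion \eqref{eq:mft} is well defined, and $K^\circ(A)=K^\infty(A)+O_*(\epsilon)$ for $\circ\in\{\rp,\rs\}$ and every nonempty $A$.
\end{proposition}

\begin{proof}
Step~2 in the proof of Proposition~\ref{prop:uniform} applies to \eqref{eq:mft}, without the terms involving $(3L)^d/N$ and $e^{-n^\gamma/C}$.
It shows by induction on $|A|$ that the series converge and that $|K^\infty(A)|\le C\jb{k_A}^{-\alpha}$ for every $\alpha$.
Hence $K^\infty$ satisfies Proposition~\ref{prop:uniform}.(ii), and restricting the sum in $\cT^\infty$ to $\KK$ changes it by $O_*(n^{-2})$.
The induction in the proof of Proposition~\ref{prop:error}.(i) now applies to the difference of \eqref{eq:closed} and \eqref{eq:mft}.
\end{proof}

\appendix

\section{Auxiliary results on cumulants and zeros}

None of the results in this appendix is new.
We include short proofs of the versions used above.

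\subsection{Cumulants of martingales}

The first identity below is a form of the Bartlett identities for martingales \cite{mykland}.
The second is a special case of the Leonov--Shiryaev formula.

\begin{lemma}\label{lem:cumulants}
Let $A$ be a finite set, and let $Y^a$ for $a\in A$ and $V^B$ for $B\subseteq A$, $|B|\ge2$, be complex processes with bounded moments of all orders.
Assume that for each $A'\subseteq A$ the function $\EE\prod_{a\in A'}Y^a_s$ is absolutely continuous with derivative $\sum_{B\subseteq A',|B|\ge2}\EE[V^B_s\prod_{a\in A'\setminus B}Y^a_s]$.
Write $Y^{A'}$ for the family $(Y^a_s)_{a\in A'}$.
Then
\[
\partial_s\kappa(Y^A)=\sum_{B\subseteq A,\,|B|\ge2}\kappa\big(V^B_s,Y^{A\setminus B}\big).
\]
Moreover, all random variables $U,U'$ with finite moments satisfy
\[
\kappa(UU',Y^A)=\kappa(U,U',Y^A)+\sum_{A_1\sqcup A_2=A}\kappa(U,Y^{A_1})\,\kappa(U',Y^{A_2}).
\]
\end{lemma}

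\begin{proof}
Take commuting variables $\theta_a$ with $\theta_a^2=0$, and let $\theta^B=\prod_{a\in B}\theta_a$, $Z=\exp(\sum_a\theta_aY^a_s)$, and $\tilde\EE U=\EE[UZ]/\EE Z$.
The coefficients of $\theta^{A'}$ in $\log\EE Z$, in $\tilde\EE U$, and in $\tilde\EE[UU']-\tilde\EE U\,\tilde\EE U'$ are $\kappa(Y^{A'})$, $\kappa(U,Y^{A'})$, and $\kappa(U,U',Y^{A'})$, respectively.
The assumption says that $\partial_s\log\EE Z=\sum_B\theta^B\,\tilde\EE V^B_s$.
Both claims follow by comparing coefficients.
\end{proof}

\subsection{A Lee--Yang property of the exclusion process}

Symmetric exclusion preserves the absence of zeros of generating polynomials in a polydisc \cite{bbl,bb}.
We need this for complex initial profiles and several times.

\begin{lemma}\label{lem:zeros}
Let $t_1,\dots,t_m\ge0$, let $\EE_\zeta$ refer to the exclusion process started at $\zeta\in\{0,1\}^{\TT_n}$, and for $v,\lambda_1,\dots,\lambda_m\in\C^{\TT_n}$ let
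\[
Z(v,\lambda)=\sum_\zeta\prod_xv(x)^{\zeta(x)}\big(1-v(x)\big)^{1-\zeta(x)}\;\EE_\zeta\exp\Big(\sum_a\sum_x\lambda_a(x)\eta_{t_a}(x)\Big).
\]
If $\|v\|_\infty<2$ and $\sum_a\|\lambda_a\|_\infty<\log\frac32$, then $0<|Z(v,\lambda)|\le8^N$.
\end{lemma}

\begin{proof}
The upper bound holds because $|v(x)|+|1-v(x)|\le5$ and the exponential is at most $(3/2)^N$ in modulus.

To a complex measure $\nu$ on configurations associate the polynomial $f(z)=\sum_\zeta\nu(\zeta)\prod_xz_x^{\zeta(x)}$.
Call it $r$-stable if it has no zeros with $\max_x|z_x-1|<r$.
The initial polynomial $\prod_x(1+v(x)(z_x-1))$ is $\frac12$-stable.
Multiplying $\nu$ by $\exp(\sum_x\lambda_a(x)\zeta(x))$ replaces $z_x$ by $e^{\lambda_a(x)}z_x$.
This turns an $r$-stable polynomial into an $r'$-stable one, where $1+r'=(1+r)e^{-\|\lambda_a\|_\infty}$.
Now $Z(v,\lambda)$ is the value at $z=1$ of the polynomial obtained by alternating these multiplications with the dynamics, and the final radius is positive.
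So it suffices to show that the dynamics preserves $r$-stability.

The dynamics on a single edge replaces $f$ by a convex combination of $f$ and of $f$ with two variables interchanged.
Fix the other variables and rescale a smaller closed disc to the unit disc.
We are left with $f(z,z')=\alpha+\beta z+\beta'z'+\alpha'zz'$, which has no zeros on the closed unit bidisc.
By the maximum principle, this property is equivalent to
\[
|\beta|<|\alpha|\qquad\text{and}\qquad|\alpha+\beta z|^2-|\beta'+\alpha'z|^2>0\ \text{ for all }|z|=1.
\]
For fixed $\alpha$, $\alpha'$, and $\beta+\beta'$, the last expression is real affine in $(\beta,\beta')$, because $|\beta|^2-|\beta'|^2=\operatorname{Re}\big((\beta-\beta')\overline{(\beta+\beta')}\big)$.
The conditions hold at $(\beta,\beta')$ and at $(\beta',\beta)$, hence on the segment between them.
Thus each edge preserves $r$-stability.
The full dynamics does so by the Lie--Trotter formula and Hurwitz's theorem; the limit is not identically zero because $f(1)$ is conserved.
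\end{proof}

\subsection{From cumulants to characteristic functions}

Bounds on finitely many cumulants determine the characteristic function up to an exponentially small error.
Related estimates can be found in \cite{ss}.

\begin{lemma}\label{lem:char}
Let $J\in\N$ be even, let $X$ be a centered real random variable with finite moments and cumulants $\kappa_\ell$, and assume that $f(z)=\sum_{\ell=2}^J\kappa_\ell z^\ell/\ell!$ satisfies $|f(z)|\le J/2$ for $|z|=e$.
Then $|\EE e^{iX}-e^{f(i)}|\le3e^{-J/2}$.
\end{lemma}

\begin{proof}
The Taylor coefficients $a_\ell$ of $e^f$ satisfy $|a_\ell|\le e^{J/2-\ell}$ by Cauchy's estimate, and $a_\ell=\EE X^\ell/\ell!$ for $\ell\le J$.
The sum $\sum_{\ell<J}a_\ell i^\ell$ differs from $\EE e^{iX}$ by at most $\EE X^J/J!=a_J\le e^{-J/2}$.
It differs from $e^{f(i)}$ by at most $\sum_{\ell\ge J}e^{J/2-\ell}\le2e^{-J/2}$.
\end{proof}

\end{document}
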